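# Type D webs: Kuperberg's spider problem for $\mathfrak{so}_{2n}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We present the category of tensor products of fundamental representations of $U_q(\mathfrak{so}_{2n})$, including both half-spin representations, by planar trivalent generators and explicit relations. This solves Kuperberg's spider problem in type $D$, the last classical type. The main tools are the Clifford vertex and the barbell of the spin Brauer category of McNamara and Savage.

## 1. Introduction

Let $\mathfrak g$ be a simple Lie algebra. Let $\mathbf{Fund}(\mathfrak g)$ be the full subcategory of type 1 $U_q(\mathfrak g)$-modules over $\mathbb C(q)$ whose objects are tensor products of fundamental modules. In 1996 Kuperberg [Ku] asked for a presentation of this pivotal category by generators and relations.

**Previous results.** Kuperberg solved the problem in rank at most 2. It was solved in type $A$ by Cautis, Kamnitzer and Morrison [CKM], in type $C$ by Bodish, Elias, Rose and Tatham [BERT], and in type $B$ by Bodish, Elias and Rose [BER] in July 2026. For type $D_n$ with $n\ge4$ there are the following partial results.

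- Bodish and Wu [BW] presented the category generated by the exterior powers for the quantum orthogonal group. It contains no spin modules.
- Wenzl [We1, We2] found generators for the centralizer algebras of tensor powers of the spin module, and showed that these algebras are quotients of coideal algebras.
- McNamara and Savage constructed full functors from the spin Brauer category [MS1] and its quantum version [MS2] to modules for the pin group and its quantum analogue. These functors are not faithful, and generators for their kernels are not given. Both papers mention webs as a possible later direction.

As noted in [BER, §1.1], no web category had appeared even for $\mathfrak{so}_8$.

**The new result.** Section 2 defines a category $\mathbf{Web}(\mathfrak{so}_{2n})$ by seven families of relations.

**Theorem 1.** *For every $n\ge3$ there is an equivalence of $\mathbb C(q)$-linear pivotal categories*
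$$F:\mathbf{Web}(\mathfrak{so}_{2n})\longrightarrow\mathbf{Fund}(\mathfrak{so}_{2n}).$$
*At $q=1$, the same generators and relations present the corresponding category of $\mathrm{Spin}(2n,\mathbb C)$-modules.*

The case $n=3$ is $\mathfrak{sl}_4$. The theorem is new for all $n\ge4$.

**Method.** We take three ideas from [MS1].

1. The Clifford relation writes a vector–spin crossing as a sum of two planar trees [MS1, Lemma 5.5].
2. Dragging a vector arc across a spin circle reduces the number of legs on the circle [MS1, Proposition 5.6].
3. A spin cup–cap is a polynomial in the barbell [MS1, Lemma 7.1], which rests on Wenzl's computation of the barbell's eigenvalues.

We rotate the third identity through a quarter turn. It then merges spin circles, and it makes every tensor product of two spin objects a summand of a sum of powers of the vector object. Faithfulness is thereby reduced to classical orthogonal invariant theory. No crossing of two spin strands is needed.

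The use of tangles and of specialization to $q=1$ follows [BERT, BW]. Relations (W1) and (W6) have type $B$ counterparts in [BER]. The role of the determinant in Section 6 is as in [LZ2].

## 2. The web category

Fix $n\ge3$. Put $[m]=(q^m-q^{-m})/(q-q^{-1})$ and
$$d_k=(-1)^{\binom n2}\prod_{i=1}^{n-k-1}(q^i+q^{-i})\quad(0\le k\le n-1),\qquad \lambda_k=(-1)^k[n-k]\quad(k\ge0).$$

**Objects.** The strict pivotal category $\mathbf{Web}(\mathfrak{so}_{2n})$ is generated by self-dual objects $\mathsf V_1,\dots,\mathsf V_{n-2}$ and *spin objects* $\mathsf S^+,\mathsf S^-$. The dual of $\mathsf S^a$ is $\mathsf S^{a^*}$, where $a^*=(-1)^na$. Edges with self-dual labels are unoriented. Write $\mathsf V_0=\mathbf 1$ and $\mathsf V=\mathsf V_1$. Edges labelled $\mathsf V$ are called *vector* edges. Diagrams are read upwards.

**Generators.** Call $k\in\{0,\dots,n-2\}$ *admissible* for signs $(a,b)$ if $ab=(-1)^{n-k}$. For each admissible $k\ge1$ there is a trivalent vertex
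$$y_k^{ab}:\mathsf V_k\to\mathsf S^a\otimes\mathsf S^b .$$
Let $y_0^{aa^*}$ be the cup. Let $\bar y_k^{ab}:\mathsf S^a\otimes\mathsf S^b\to\mathsf V_k$ be the half-turn rotation of $y_k^{b^*a^*}$.

There is exactly one way to attach a vector leg to a given side of a labelled spin edge. Along an oriented spin line the sign changes at each such vertex, so one label determines the others. We therefore usually omit the signs.

**Notation.** The *barbell*
$$B:\mathsf S^a\otimes\mathsf S^b\to\mathsf S^{-a}\otimes\mathsf S^{-b}$$
consists of two vertical spin lines joined by a vector rung.

Draw a morphism $f$ with target $\mathsf S^a\otimes\mathsf S^b$ with its two spin ends pointing left and right. The juxtaposition $fg$ joins the right end of $f$ to the left end of $g$. Composition is written $\circ$, and $B^r$ is a composition power. We use the following notation.

- $x=y_1$. Thus $x^r$ is a horizontal spin line with $r$ vector legs below it, and $x^0=y_0$.
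- $u$ is the half-turn rotation of $x$, a spin line with one vector leg above it.
- $\langle f\rangle=B\circ f$ is $f$ with a vector arc attached above it.
- $p=y_0\circ\mathrm{cap}_{\mathsf V}$ is a bare spin line with a vector cap below it.
- $Q^a=\bar y_1^{ab}\circ x^3:\mathsf V^{\otimes3}\to\mathsf V$ is a spin circle with four outward legs.

In the pictures below, spin edges are doubled.

```
                                           +--------+
   ‖    ‖                                  |        |
   o----o        ===o==o==o===          ===o==o==o==o===
   ‖    ‖           |  |  |                   |  |

     B                x^3                    <x^2>
```

**Relations.** We impose the following for all consistent choices of signs. Sums run over admissible $k$.

$$\bar y_l\circ y_k=\delta_{kl}\,d_k\,\mathrm{id}\qquad(0\le k,l\le n-2)\tag{W1}$$

$$B\circ y_k=\lambda_k\,y_k\qquad(0\le k\le n-2)\tag{W2}$$

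$$\langle x^2\rangle=[n-2]\,x^2+p\tag{W3}$$

$$Q^+=Q^-=:Q\tag{W4}$$

$$\langle x^3\rangle=-[n-3]\,x^3-d_2^{-1}\,x\circ Q\tag{W5}$$

$$B=\sum_k\frac{\lambda_k}{d_k}\,y_k\circ\bar y_k\qquad\text{on }\mathsf S^a\otimes\mathsf S^a\tag{W6}$$

$$B^2=\mathrm{id}+\sum_k\frac{[n-k]^2-1}{d_k}\,y_k\circ\bar y_k\qquad\text{on }\mathsf S^a\otimes\mathsf S^{-a}\tag{W7}$$

In particular a spin circle equals $d_0$, and
$$\langle x^0\rangle=[n]x^0,\qquad\langle x\rangle=-[n-1]x.\tag{1}$$
We call $\langle x^0\rangle$ a *bump*. A quarter turn exchanges $Q^+$ and $Q^-$, so (W4) says that $Q$ is rotation invariant.

**Example.** For $\mathfrak{so}_8$ we have $d_0=[7]+1$, $d_1=[4]$ and $d_2=[2]$. Relation (W7) reads $B^2=\mathrm{id}+[2]\,y_1\circ\bar y_1$. This is (W3) with the three 8-dimensional labels permuted by triality.

**Scalars.** Put
$$v=q^{1/2},\qquad\kappa=v^{1-2n},\qquad\delta=[n](q^{n-1}+q^{1-n}).$$
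Let $A=\mathbb C[v]_{(v-1)}$. Each $d_k$ is a unit in this local ring, as is $[i]^2-[j]^2$ whenever $|i|\ne|j|$. The presentation therefore defines a category $\mathcal W_A$ over $A$.

Presentations commute with base change. Hence $\mathcal W_A\otimes_A\mathbb C(v)$ is the scalar extension of $\mathbf{Web}(\mathfrak{so}_{2n})$, and $\mathcal W_1=\mathcal W_A/(v-1)$ is the category presented at $q=1$.

## 3. Crossings

This section uses only the *basic relations*: (W1) and (W2) for $k,l\le1$, and (W3)–(W5). Its conclusions hold in any $A$-linear pivotal category with vertices satisfying these relations. All diagrams in this section have only vector and spin edges.

Define the crossing of a vertical vector strand over a horizontal spin line to be
$$v\,xu+v^{-1}ux.\tag{2}$$
Define the vector crossing whose bottom-left strand passes over to be
$$c=q\,\mathrm{id}+q^{-1}E-d_2^{-1}Q\ \in\mathrm{End}(\mathsf V^{\otimes2}).\tag{3}$$
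Here $E$ is the cup–cap, and $Q$ is drawn with two legs down and two up. Both expressions are invariant under a half turn. So any diagram in which vector strands cross over other edges denotes a well-defined morphism. A *tangle* is such a diagram with only vector strands and no vertices.

Let $\Omega(f)$ be obtained from $f$ by adding a vector strand that starts below, crosses over the left spin end, runs above $f$, and crosses back down over the right spin end. By (2),
$$\Omega(f)=\langle xfx\rangle+q\,x\langle fx\rangle+q^{-1}\langle xf\rangle x+x\langle f\rangle x.\tag{4}$$

**Lemma 2.**

(a) *A simple arc of a vector strand that passes over everything it meets can be rerouted, still passing over everything, without changing the morphism.*

(b) *Bringing the leg of $u$ down over the spin line to the right of its vertex gives $\kappa x$. Bringing it down to the left gives $\kappa^{-1}x$.*

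(c) *The Clifford relation $x^2\circ c=-q^{-1}x^2+q^{-n}p$ holds.*

(d) *The tangles with a fixed boundary span a finitely generated $A$-module.*

*Proof.* (a) From (1), (4) and $[2][n-1]=[n]+[n-2]$ we obtain
$$\Omega(x^0)=\langle x^2\rangle-[n-2]x^2.\tag{5}$$
By (W3) this equals $p$. That is the second Reidemeister move over a spin edge.

From (1), (4) and (W3) we obtain
$$\Omega(x)=\langle x^3\rangle+[n-3]x^3+q\,xp+q^{-1}px.\tag{6}$$
By (W5) and (3), this equals $x\circ(\mathrm{id}\otimes\mathrm{cap})\circ(c\otimes\mathrm{id})$. So passing over both spin legs of a vertex equals passing over its vector leg. Together with the previous move, this lets a strand pass over a vertex in every direction.

For the second Reidemeister move over a vector edge, insert a spin bigon in the lower edge using (W1). Slide both crossings into the bigon, undo them over the two spin edges, and remove the bigon.

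Thus a strand can be moved over every crossingless diagram. It can also be moved over crossings, because they are linear combinations of crossingless diagrams.

(b) By (1) and (2), the two diagrams equal
$$v\langle x\rangle+v^{-1}[n]x=\kappa x\qquad\text{and}\qquad v[n]x+v^{-1}\langle x\rangle=\kappa^{-1}x.$$

(c) In $x^2\circ c$, move the upper strand over the left vertex by (a). Apply (b), rotated through a half turn, at the right vertex. The result is
$$\kappa\bigl(v\,x\langle x\rangle+v^{-1}\langle x^2\rangle\bigr)=-q^{-1}x^2+q^{-n}p.$$

(d) By (a), tangles are invariant under regular isotopy. The opposite crossing $c'$ is the quarter turn of $c$, so
$$c-c'=(q-q^{-1})(\mathrm{id}-E).$$
Inserting a bigon in a vector circle and removing the resulting bump shows that the circle equals $[n]d_0/d_1=\delta$. Similarly $Q\circ\mathrm{cup}=[n]d_1\,\mathrm{cup}$. Hence
$$c\circ\mathrm{cup}=\bigl(q+q^{-1}\delta-[n](q^{n-2}+q^{2-n})\bigr)\,\mathrm{cup}=q^{1-2n}\,\mathrm{cup},$$
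and likewise $c'\circ\mathrm{cup}=q^{2n-1}\mathrm{cup}$.

These are the Kauffman skein relations. Changing crossings and inducting on their number shows, as usual, that one descending tangle for each matching of the endpoints suffices to span [Mo]. ∎

**Lemma 3.** *For every $r\ge0$,*
$$B\circ x^r=\lambda_r\,x^r+x^{r-2}\circ t_r,$$
*where $t_r$ is an $A$-linear combination of tangles from $r$ to $r-2$ points. The last term is absent for $r\le1$.*

*Proof.* The cases $r=0,1$ are (1). By Lemma 2(a), $\Omega(x^r)$ is $x^r$ composed with a tangle. Put $f=x^r$ in (4) and solve for $\langle x^{r+2}\rangle$. By induction, modulo terms $x^r\circ t$, the result is
$$-([2]\lambda_{r+1}+\lambda_r)\,x^{r+2}=\lambda_{r+2}\,x^{r+2}.\qquad∎$$

## 4. The functor

We treat generic $q$ and $q=1$ together. Let $V_k$ be the simple module of highest weight $\varpi_k=\epsilon_1+\dots+\epsilon_k$ for $0\le k\le n-1$, and put $V=V_1$. Let $S^a$ have highest weight $\omega_a=\frac12(\epsilon_1+\dots+\epsilon_{n-1}+a\epsilon_n)$.

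We multiply the usual pivotal structure by $(-1)^{\langle\mu,2\rho^\vee\rangle}$ on the simple module of highest weight $\mu$. Every self-dual simple module is then symmetrically self-dual, so it can label an unoriented edge [ST].

We use the following standard facts.

- The categorical dimensions are $\dim S^a=d_0$ and $\dim V=\delta$. The twist on $V$ is $q^{2n-1}=\kappa^{-2}$.
- $V\otimes S^a$ is the sum of $S^{-a}$ and the Cartan component, of highest weight $\epsilon_1+\omega_a$. The double braiding acts on these by $\kappa^2$ and $q$ respectively.
- With $C^{ab}$ simple of highest weight $\omega_a+\omega_b$,
$$S^a\otimes S^b=C^{ab}\oplus\bigoplus_{k\text{ admissible}}V_k.\tag{7}$$
In particular $C^{a,-a}=V_{n-1}$.

The braiding of $V$ with $S^a$ is $v$ times a map defined over $\mathbb C(q)$. We compute over $\mathbb C(v)$, but all vertices and dualities will be defined over $\mathbb C(q)$.

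Put $S=S^+\oplus S^-$. The space $\mathrm{Hom}(V,S\otimes S)$ is a sum of two lines, indexed by the sign of the left spin end. For $x$ in this space, define $\tau x$ by rotating $x$ through a half turn and bringing its leg down over the spin line to the right of the vertex, using the braiding of modules. Define $\tau'x$ in the same way, going to the left.

**Lemma 4.** *We can choose $x$ with both components nonzero, a self-duality of $V$, and a sign $\eta$, so that:*

(i) *$\langle x^0\rangle=[n]x^0$;*

(ii) *$\tau x=\eta\kappa x$;*

(iii) *the braiding of a vector strand over a spin line is $\eta(v\,xu+v^{-1}ux)$.*

*Proof.* At $q=1$, take Clifford multiplication divided by $\sqrt2$, and $\eta=1$. By [MS1, Theorem 6.1 and Lemmas 5.2, 5.4, 5.5], unscaled Clifford multiplication has bump $2n$, is fixed by $\tau$, and makes $xu+ux$ equal to twice the flip. This gives (i)–(iii).

Now let $q$ be generic.

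*The bump.* Suppose both components of $x$ are nonzero. Each bump is a nonzero scalar, because $S^{-a}$ occurs exactly once in $V\otimes S^a$. On either side of the line and with either label, the bump closes up to the same theta graph on the sphere. Since $\dim S^+=\dim S^-$, all these scalars agree. Rescaling the self-duality of $V$ makes them $[n]$ and does not change $\tau$.

*The choice of $x$.* The second Reidemeister move gives $\tau'\tau=\mathrm{id}$. Sliding the leg of $\tau x$ over the vertex gives $\tau'x$ with a negative curl. So $\tau=\kappa^2\tau'$, and $\kappa^{-1}\tau$ is an involution defined over $\mathbb C(q)$.

If $n$ is even, this involution exchanges the two lines. Take a nonzero fixed vector $x$ and $\eta=1$.

If $n$ is odd, it acts on the two lines by signs $\eta_+$ and $\eta_-$. Take any $x$ with both components nonzero. Pull the arc of an upper bump down over the spin segment between its two vertices. This applies $\tau$ at one vertex and $\tau'$ at the other, and the two vertices lie in different lines. So the upper bump is $\eta_+\eta_-$ times the lower bump. Hence $\eta_+=\eta_-=:\eta$. This proves (i) and (ii).

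*The crossing.* Let $O$ and $U$ be a vertical vector strand passing over and under a horizontal spin line. Regard the bottom and right ends as inputs. Then $O=qU$ on the Cartan component and $O=\kappa^2U$ on the spin summand. Therefore
$$v^{-1}O-vU=z\,ux$$
for a scalar $z$.

Join the top end to a new vertex further left on the spin line. This sends $O$, $U$ and $ux$ to $\eta\kappa x$, $\eta\kappa^{-1}x$ and $[n]x$. Thus $z[n]=\eta(q^{-n}-q^n)$, and $z=\eta(q^{-1}-q)$.

Next regard the left and bottom ends as inputs. Then $U=qO$ on the Cartan component and $U=\kappa^2O$ on the spin summand. Joining the top end to a new vertex on the right sends $U$, $O$ and $xu$ to $\eta\kappa x$, $\eta\kappa^{-1}x$ and $[n]x$. So
$$v^{-1}U-vO=z\,xu$$
with the same $z$. Solving the two equations for $O$ gives (iii). ∎

**Proposition 5.** *There is a pivotal functor $F:\mathbf{Web}(\mathfrak{so}_{2n})\to\mathbf{Fund}(\mathfrak{so}_{2n})$ with $\mathsf V_k\mapsto V_k$ and $\mathsf S^a\mapsto S^a$. There is a corresponding functor $F_1$ on $\mathcal W_1$, and $F_1(c)$ is the flip.*

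*Proof.* Choose $y_1=x$ as in Lemma 4.

*Step 1: the basic relations.* A spin circle equals $d_0$. Taking traces shows that the bigon on $V$ is $[n]d_0/\delta=d_1$. Lemma 4 gives $\kappa x=v\langle x\rangle+v^{-1}[n]x$, so $\langle x\rangle=-[n-1]x$. Thus (1) holds.

Since $\eta^2=1$, formula (4) holds for the braiding of modules, and hence so does (5). Naturality of the braiding gives $\Omega(x^0)=p$. This is (W3), and (6) follows.

Naturality also gives $\Omega(x)=x\circ X$, where $X:V^{\otimes3}\to V$ joins inputs 1 and 3 by an arc braided over strand 2. Put
$$K=X-q\,\mathrm{id}\otimes\mathrm{cap}-q^{-1}\mathrm{cap}\otimes\mathrm{id}.$$
Then (6) reads $\langle x^3\rangle+[n-3]x^3=x\circ K$. Compose with $\bar y_1$ and use the rotated relation $\bar y_1\circ B=-[n-1]\bar y_1$. For both signs $a$ we get
$$-[n-1]Q^{-a}+[n-3]Q^a=d_1K.$$
Subtracting the two equations gives (W4). Then $K=-Q/d_2$, since $[n-1]-[n-3]=d_1/d_2$. This proves (W5). It also shows that (3) is the braiding of $V$ with itself. All of Section 3 now applies to modules.

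*Step 2: nonvanishing.* Let $\gamma:V\otimes S^a\to S^{-a}$ be the rotation of $x$. Let $z_\epsilon\in V$ and $s_\mu\in S^a$ be weight vectors. We claim that $\gamma(z_\epsilon\otimes s_\mu)\ne0$ whenever $\epsilon+\mu$ is a weight of $S^{-a}$.

The Weyl group is transitive on such pairs $(\epsilon,\mu)$, and $\gamma\ne0$. So it suffices to show that a simple reflection $s_\alpha$ preserves nonvanishing. The numbers $(\epsilon,\alpha)$ and $(\mu,\alpha)$, and their sum, lie in $\{0,\pm1\}$.

- If both numbers vanish, the pair is fixed.
- If exactly one vanishes, $\gamma$ restricts to a map between two 2-dimensional simple $U_q(\mathfrak{sl}_2)$-modules.
- If neither vanishes, $\gamma$ restricts to an invariant pairing of two such modules.

In the last two cases, the coefficients at the pair and at its reflection vanish together. This proves the claim.

*Step 3: the spectrum of $B^2$.* Let $1\le k\le n-1$ and $ab=(-1)^{n-k}$. Consider the vector
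$$w=x^k(z_{\epsilon_1}\otimes\dots\otimes z_{\epsilon_k})\in S^a\otimes S^b,$$
which has weight $\varpi_k$. Since $k<n$, each half-spin module has a weight whose first $k$ coordinates are $-\frac12$. Applying Step 2 $k$ times, starting from this weight, shows that $w\ne0$.

A summand of (7) whose highest weight has more than $k$ nonzero coordinates does not occur in $V^{\otimes k}$. A summand $V_j$ with $j<k$ does not have the weight $\varpi_k$. Hence $w\in V_k$.

The weight $\varpi_k$ does not occur in $V^{\otimes(k-2)}$, so the error term in Lemma 3 kills $z_{\epsilon_1}\otimes\dots\otimes z_{\epsilon_k}$. Applying that lemma twice gives $B^2w=[n-k]^2w$.

Thus $B^2=[n-k]^2$ on $V_k$. In particular $B^2=1$ on $C^{a,-a}$. Finally, $B$ kills $C^{aa}$, because this module does not occur in $S^{-a}\otimes S^{-a}$.

*Step 4: the remaining vertices.* For $2\le k\le n-2$, choose a nonzero $y_k^{ab}$ for one of the two admissible pairs of signs. Put
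$$y_k^{-a,-b}=\lambda_k^{-1}B\circ y_k^{ab}.$$
By Step 3, (W2) holds for both pairs.

The two bigons $\bar y_k\circ y_k$ are nonzero scalars, because (7) is multiplicity free. They are equal: evaluate $\bar y_k^{-a,-b}\circ B\circ y_k^{ab}$ once by (W2) and once by its rotation. Rescale the self-duality of $V_k$ to make both equal to $d_k$. For $k\ne l$, (W1) is Schur's lemma.

Now $d_k^{-1}y_k^{ab}\circ\bar y_k^{ab}$ is the projection onto $V_k$ in (7). By (W2) and Step 3, the two sides of (W6) agree on every summand of (7), and so do the two sides of (W7). ∎

## 5. A finite spanning set

In this section we work in $\mathcal W_A$.

**Lemma 6.** *For all signs $a,b$:*

(a) *$\prod_{j=0}^n(B^2-[j]^2)=0$ on $\mathsf S^a\otimes\mathsf S^b$.*

(b) *Every composite $y_k^{a'b'}\circ\bar y_k^{ab}$ is a polynomial in $B$ over $A$.*

(c) *There are $\alpha_r\in A$, almost all zero, such that*
$$\mathrm{id}_{\mathsf S^a\otimes\mathsf S^b}=\sum_r\alpha_r\;x^r\circ\overline{x^r},\tag{8}$$
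*where the bar denotes the half-turn rotation.*

*Proof.* By (W1), the morphisms $P_k=d_k^{-1}y_k^{ab}\circ\bar y_k^{ab}$ are orthogonal idempotents. By (W2), (W6) and (W7),
$$B^2=\sum_k[n-k]^2P_k+\theta\Bigl(\mathrm{id}-\sum_kP_k\Bigr),$$
where $\theta=0$ if $a=b$ and $\theta=1$ otherwise. This gives (a).

Since $n-k\ge2$, the differences between these eigenvalues are units in $A$. By Lagrange interpolation, each $P_k$ is a polynomial in $B^2$. The only other labelling in (b) is $(a',b')=(-a,-b)$, and then the composite is $d_k\lambda_k^{-1}B\circ P_k$.

For (c), take $k=0$ in (b) and rotate through a quarter turn. The four labelled cup–caps become the four identities of the objects $\mathsf S^a\otimes\mathsf S^b$. The ladder $B^r$ becomes $x^r\circ\overline{x^r}$. ∎

**Corollary 7.** *Let $Y$ be a word in the generating objects. If $Y$ has an odd number of spin letters, then $\mathrm{Hom}(Y,\mathbf 1)=0$. Otherwise $\mathrm{id}_Y$ is a finite sum of morphisms that factor through powers of $\mathsf V$.*

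*Proof.* Every vertex has two spin ends, which gives the first claim. By (W1), each $\mathsf V_k$ is a retract of a product of two spin objects. So in the even case $Y$ is a retract of a product of an even number of spin objects. Apply (8) to consecutive pairs. ∎

For even $r$, let
$$T_r^a=\bar y_0^{aa^*}\circ x^r:\mathsf V^{\otimes r}\to\mathbf 1.$$
This is an empty spin circle with $r$ outward legs.

**Proposition 8.** *The $A$-module $\mathrm{Hom}(\mathsf V^{\otimes m},\mathbf 1)$ is spanned by tangles and by the morphisms $T_{2n}^+\circ t$ with $t$ a tangle. Every morphism space of $\mathcal W_A$ is finitely generated.*

*Proof.* Take a web from $\mathsf V^{\otimes m}$ to $\mathbf 1$.

*Step 1: remove the labels $k\ge2$.* Insert a bigon in each closed $\mathsf V_k$-circle. Every $\mathsf V_k$-edge now has a neighbourhood of the form $y_k\circ\bar y_k$. Replace it using Lemma 6(b).

Only vector and spin edges remain, and the spin edges form disjoint simple closed curves. If there are no such curves, add one and divide by $d_0$. From now on we allow the crossings of Section 3.

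*Step 2: merge the spin circles.* If there are at least two circles, then some two of them bound a common region of the complement of all the circles. Join these two by a path in that region, transverse to the vector strands. By Lemma 2(a), we may push a finger of one circle along the path, under the vector strands, until it is next to the other circle.

Apply (8) to the two adjacent spin edges. In every resulting term the two circles have been merged. By induction we may assume that there is exactly one circle.

*Step 3: empty the circle.* By Lemma 2(b), we may make all legs leave the circle on the outside, at the cost of new crossings and unit scalars. By Lemma 2(a), we may slide the vertices along the circle, under the strands that cross it, until the vertices are consecutive.

The interior of the circle now contains a tangle whose ends all pass over the remaining arc. Decompose this tangle into cups, caps and crossings. Retract the arc under these one at a time, again by Lemma 2(a). The interior becomes empty.

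Finally carry the circle to the top of the diagram, passing over it each strand met on the way. We obtain a morphism $T_r^a\circ t$ with $t$ a tangle.

*Step 4: reduce the number of legs.* Let $r>0$ be even. Write $\equiv$ for equality modulo the span of the morphisms $T_{r-2}^{\pm}\circ t$. Compose Lemma 3 with $\bar y_0$ and use $\bar y_0\circ B=[n]\bar y_0$. This gives
$$[n]\,T_r^a\equiv[n-r]\,T_r^{-a}$$
for both signs $a$. Hence $([n]^2-[n-r]^2)\,T_r^a\equiv0$.

The coefficient is a unit unless $r=2n$. For $r=2n$, the displayed relation says $T_{2n}^-\equiv-T_{2n}^+$. Since $T_0^a=d_0$, induction on $r$ proves the first assertion.

By Lemma 2(d), $\mathrm{Hom}(\mathsf V^{\otimes m},\mathbf 1)$ is therefore finitely generated. By Corollary 7, so is every $\mathrm{Hom}(Y,\mathbf 1)$. By duality, so is every morphism space. ∎

## 6. The classical case

Let $\mathcal B$ be the Brauer category over $\mathbb C$ with loop value $2n$. Let $\pi_r$ be its antisymmetrizing idempotent on $r$ strands. Let $G$ be the standard functor from $\mathcal B$ to $\mathrm O(2n)$-modules. We use the fundamental theorems of invariant theory in the following form.

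**Theorem** ([LZ1, Theorem 4.8]). *The functor $G$ is full, and its kernel is the tensor ideal generated by $\pi_{2n+1}$.*

At $v=1$, the relations in the proof of Lemma 2(d) are those of the Brauer category. They give a monoidal functor $\Psi:\mathcal B\to\mathcal W_1$. By Proposition 5, $F_1\Psi=G$ on the underlying linear maps. Lemma 2(c) becomes
$$x^2+x^2\circ c=p.\tag{9}$$

**Lemma 9.** *We have $\Psi(\pi_{2n+1})=0$. Consequently $\ker G\subseteq\ker\Psi$.*

*Proof.* Put $M=2n+1$, and omit $\Psi$ from the notation. A Brauer diagram from $M$ to $M-2$ points joins two of its inputs, so it kills $\pi_M$. By Lemma 3,
$$B^2\circ x^M\circ\pi_M=(n+1)^2\,x^M\circ\pi_M.$$
The number $(n+1)^2$ is not a root of the polynomial in Lemma 6(a). Hence $x^M\circ\pi_M=0$.

We now remove the legs from the spin line one at a time. Put
$$Z_j=(\mathrm{id}_{\mathsf V}^{\otimes j}\otimes x^{M-j})\circ\pi_M.$$
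We have shown that $Z_0=0$ for both labellings of the spin line. Suppose that $Z_j=0$ for both labellings, and that $r=M-j\ge1$.

Number the inputs of $x^{r+1}$ by $0,\dots,r$. Repeated use of (9) gives
$$x^{r+1}-(-1)^r\,x^{r+1}\circ\sigma=\sum_{i=1}^r(-1)^{i-1}\,x^{r-1}\circ\mathrm{cap}_{0i}.$$
Here $\sigma$ moves input 0 to the far right, and $\mathrm{cap}_{0i}$ joins inputs $0$ and $i$.

Feed the last $r$ outputs of $\pi_M$ into inputs $1,\dots,r$. Bend input 0 upwards on the left, so that it becomes output number $j+1$. By antisymmetry, the right side becomes $rZ_{j+1}$.

The first term on the left contains $Z_j$ as a subdiagram. So does the second, once strand 0 has been moved over the other $r$ vertices by Lemma 2(a). Both terms vanish, so $Z_{j+1}=0$.

Thus $Z_M=\pi_M\otimes y_0=0$. Closing the spin line gives $d_0\pi_M=0$. ∎

**Proposition 10.** *The functor $F_1$ is fully faithful.*

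*Proof.* By duality it suffices to treat the spaces $\mathrm{Hom}(Y,\mathbf 1)$. If $Y$ has an odd number of spin letters, then $F_1(Y)$ has no zero weight, and both morphism spaces vanish. By Corollary 7, the remaining cases reduce to $Y=\mathsf V^{\otimes m}$.

Put $\Delta=T_{2n}^+\circ\Psi(\pi_{2n})$. By (9), $T_{2n}^+-\Delta$ lies in the span of the morphisms $T_{2n-2}^+\circ t$. By Step 4 of Proposition 8, it lies in the image of $\Psi$. So by Proposition 8, every morphism $\mathsf V^{\otimes m}\to\mathbf 1$ has the form
$$h=\Psi(f)+\Delta\circ\Psi(g),\qquad f\in\mathcal B(m,0),\quad g=\pi_{2n}\circ g\in\mathcal B(m,2n).$$

Let $e_1,\dots,e_{2n}$ be an orthonormal basis of $V$. The value of the alternating form $F_1(\Delta)$ on this basis is a nonzero multiple of the trace of the Clifford element $e_1\cdots e_{2n}$ on a half-spin module. That element acts there by a nonzero scalar. Hence $F_1(\Delta)$ is a nonzero multiple of the determinant.

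Suppose $F_1(h)=G(f)+F_1(\Delta)\circ G(g)=0$. A reflection in $\mathrm O(2n)$ fixes the first term and negates the second, so both terms vanish. The determinant is injective on $\Lambda^{2n}V$, so $G(g)=0$. By Lemma 9, $\Psi(f)=0$ and $\Psi(g)=0$. Thus $h=0$.

Conversely, an $\mathrm{SO}(2n)$-invariant form on $V^{\otimes m}$ is the sum of an $\mathrm O(2n)$-invariant form and a form that transforms by the determinant character. The latter is $F_1(\Delta)$ composed with an $\mathrm O(2n)$-map $V^{\otimes m}\to\Lambda^{2n}V$. Since $G$ is full, both summands lie in the image of $F_1$. ∎

## 7. Proof of Theorem 1

Both functors are essentially surjective by construction. Proposition 10 therefore proves the statement at $q=1$.

For generic $q$, it suffices to show that $F$ is bijective on each $\mathrm{Hom}(Y,\mathbf 1)$ after extending scalars to $\mathbb C(v)$. Put
$$H=\mathrm{Hom}_{\mathcal W_A}(Y,\mathbf 1),\qquad s=\dim\mathrm{Hom}_{\mathfrak{so}_{2n}}(F_1Y,\mathbb C).$$
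Tensor product multiplicities at generic $q$ equal the classical ones. So $\mathrm{Hom}_{U_q}(FY,\mathbf 1)$ also has dimension $s$.

By Proposition 10 and classical semisimplicity, the spaces $\mathrm{Hom}_{\mathcal W_1}(Y,\mathbf 1)$ and $\mathrm{Hom}_{\mathcal W_1}(\mathbf 1,Y)$ have dimension $s$ and are dual under composition. Lift a pair of dual bases to morphisms $f_1,\dots,f_s:Y\to\mathbf 1$ and $g_1,\dots,g_s:\mathbf 1\to Y$ in $\mathcal W_A$.

By Proposition 8, $H$ is finitely generated. Nakayama's lemma shows that the $f_i$ generate $H$. For the same reason, $\mathrm{id}_{\mathbf 1}$ generates $\mathrm{End}_{\mathcal W_A}(\mathbf 1)$. So we may write
$$f_i\circ g_j=\Gamma_{ij}\,\mathrm{id}_{\mathbf 1},\qquad\Gamma_{ij}\in A.$$
The matrix $\Gamma$ is the identity modulo $v-1$, so it is invertible.

Applying $F$ gives $F(f_i)\circ F(g_j)=\Gamma_{ij}$. Hence the $s$ morphisms $F(f_i)$ are linearly independent, and they form a basis of $\mathrm{Hom}_{U_q}(FY,\mathbf 1)$ over $\mathbb C(v)$. Thus $F$ sends the spanning family $f_1,\dots,f_s$ of $H\otimes_A\mathbb C(v)$ to a basis, and so it is bijective on this space. ∎
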